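\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\odap}{\mathord{<}\omega}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hb}{\hat{\mathbf{b}}}
\newcommand{\sm}{\setminus}
\newcommand{\given}{\quad\text{given}\quad}

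\begin{document}

\title{Relative exchangeability and the homology of types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when every random structure that is exchangeable relative to a fixed $\omega$-categorical structure has an Aldous--Hoover representation, with random variables indexed by finite sets of points and equivalence classes. This happens exactly when these sets account for all imaginaries and certain complexes of types are acyclic. The criterion replaces the amalgamation and orderliness hypotheses of Crane and Towsner. It shows, in particular, that the representation holds over every free amalgamation class in a finite relational signature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By the theorem of Aldous and Hoover \cite{Aldous,Hoover}, an exchangeable random structure can be built from independent random variables, one for each finite set. Later work has asked how much of this survives when the symmetric group is replaced by the automorphism group of a reference structure $\M$. The known representation theorems either treat particular structures, or assume that all higher amalgamation problems can be solved, perhaps after labeling some equivalence classes. Here we give a condition on $\M$ which is both necessary and sufficient.

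We begin with some notation. Throughout, $\M$ is a countably infinite $\omega$-categorical structure with universe $M$, so that $G=\Aut(\M)$ has finitely many orbits on each $M^n$. Ultrahomogeneous structures in finite relational signatures are examples. A random relational structure $\mathfrak{X}$ on $M$ is \emph{$\M$-exchangeable} if its law is $G$-invariant. For finite $s\subseteq M$, let $\tp_{\mathfrak{X}}(s)$ list the relations of $\mathfrak{X}$ that hold among elements of $s$. An ultrahomogeneous $\M$ has \emph{$n$-DAP} if any compatible structures from its age on the $(n-1)$-element subsets of an $n$-element set have an amalgam in the age. It has \emph{$\odap$-DAP} if this holds for all $n$.

\begin{theorem}[Ackerman \cite{Ackerman}, Crane--Towsner \cite{CT1}]
If $\M$ is ultrahomogeneous with $\odap$-DAP, then every $\M$-exchangeable structure has the law of a structure $\mathfrak{Y}$ given by
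\begin{equation}\label{eq:rep}
\tp_{\mathfrak{Y}}(s)=f_{|s|}\big(\M|_s,(\xi_t)_{t\subseteq s},(\prec_t)_{t\subseteq s}\big).
\end{equation}
Here the $f_n$ are Borel and commute with relabeling, each $\xi_t$ is uniform in $[0,1]$, each $\prec_t$ is a uniform ordering of $t$, and all these variables are independent.
\end{theorem}

The result closest to ours is that of Crane and Towsner \cite{CT2}. They allow $\odap$-DAP to fail because of a ``strongly orderly'' sequence of equivalence relations, and add random variables indexed by sets of equivalence classes. This covers the hierarchical arrays of Austin and Panchenko \cite{AP}; see \cite{JLSY,Lee} for arrays indexed by directed acyclic graphs. Outside this setting, Kallenberg \cite[Chapter 7]{Kallenberg} treats $(\mathbb{Q},<)$, and there are two general results for random structures of restricted arity. Jahel and Tsankov \cite{JT} handle unary structures, assuming that $\M$ has no algebraicity and weakly eliminates imaginaries. Braunfeld, Jahel and Marimon \cite{BJM} prove that structures of arity at most $k$ are exchangeable when the age of $\M$ is ``$k$-overlap closed''.

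Our main result, Theorem \ref{thm:main}, characterizes the structures over which a representation as in \cite{CT2} always exists. To describe it when there are no equivalence relations, fix a finite set $A$ and a nonalgebraic $1$-type $p$ over $A$. The types over $A$ of tuples of distinct realizations of $p$ form a complex, whose face maps delete a variable. The property $\odap$-DAP makes the boundary of every simplex fillable by a single simplex. We show that what matters is only whether every cycle is a boundary. It follows that \eqref{eq:rep} holds, in all arities, over the generic triangle-free graph, the generic tetrahedron-free hypergraph, and every other free amalgamation class. It also holds over the generic partial order, and it fails over the dense circular order.

Several ingredients of the proof come from elsewhere. We start from the pairwise independence theorem of \cite{JT}, and we use Austin's sated extensions \cite{Austin} and Gowers' repeated Cauchy--Schwarz argument \cite{Gowers}. Deducing a representation from higher conditional independence is the classical route; see \cite[Chapter 7]{Kallenberg} and \cite[Appendix B]{Hrushovski}. Homology groups of types, built from independent tuples, were introduced by Goodrick, Kim and Kolesnikov \cite{GKK} to study amalgamation. Our obstruction generalizes the parity examples of \cite{BJM}. The main new step is that the local representations of a suitable factor form a Kan fibration over a complex of types, so that contractibility of the complex yields a global representation.

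\section{Setting and Examples}\label{sec:setting}

\subsection{Blurs and Frames}

We first axiomatize the sets that index the random variables. The word ``blur'' is taken from \cite{CT2}.

\begin{definition}
Let $G$ act by order automorphisms on a countable partial order $\Omega$ in which each element has finitely many predecessors. A \emph{blur} is a finite downward closed subset of $\Omega$. A \emph{system of blurs} is such an $\Omega$ together with an open subgroup $G_A\leq G$ for each blur $A$, such that:
\begin{itemize}
\item[(B1)] $G_{gA}=gG_Ag^{-1}$, and $G_B\leq G_A$ when $A\subseteq B$. The group $G_A$ fixes $A$ pointwise and has finite index in the setwise stabilizer of $A$.
\item[(B2)] Every open subgroup of $G$ contains some $G_A$.
\item[(B3)] Every $x\in\Omega\sm A$ has an infinite $G_A$-orbit.
\end{itemize}
The system has the \emph{intersection property} if $\langle G_A,G_B\rangle=G_{A\cap B}$ for all blurs $A,B$.
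\end{definition}

By (B3) and Neumann's lemma \cite[Lemma 4.2.1]{Hodges}, for all blurs $A,B,D$,
\begin{equation}\label{eq:neumann}
\text{there is }g\in G_A\text{ with }gB\cap D\subseteq A.
\end{equation}
Choose a representative $A^\circ$ of each orbit of blurs. A \emph{frame} of $A$ is a coset $gG_{A^\circ}$ with $gA^\circ=A$. Each blur $A$ has finitely many frames, and the stabilizer of each of them is $G_A$.

\begin{example}\label{ex:basic}
If $\M$ is ultrahomogeneous with $2$-DAP, take $\Omega=M$ with the trivial order, and let $G_A$ be the pointwise stabilizer. A frame of $A$ is an isomorphism $\M|_{A^\circ}\to\M|_A$. Here the intersection property is the familiar group-theoretic form of weak elimination of imaginaries.
\end{example}

\begin{example}\label{ex:CT}
In the setting of \cite{CT2}, $\Omega$ consists of the points and of the classes of the relations with infinitely many classes, a smaller class lying above a larger one. The blurs of \cite{CT2} are the antichains generating ours. The group $G_A$ fixes $A$, and also those classes of the remaining relations that have a finite orbit over $A$. Frames then play the role of both the orderings $\prec_\tau$ and the labelings $\eta_r$ of \cite{CT2}.
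\end{example}

\subsection{Arrays}

Let $H\leq G$ be open. An \emph{$H$-array} is a family $X=(X_e)_{e\in I}$ of $[0,1]$-valued random variables with $H$-invariant law, where $I$ is a countable $H$-set with open stabilizers. Then $H$ acts on the functions of $X$, modulo null sets, by $gX_e=X_{ge}$. An \emph{extension} of $X$ is an $H$-array containing $X$ as a subfamily. Every $\M$-exchangeable structure in a countable signature is a $G$-array.

The \emph{noise} consists of a pair $\nu_A=(\xi_A,\varphi_A)$ for each blur $A$, where $\xi_A$ is uniform in $[0,1]$, $\varphi_A$ is a uniform frame of $A$, and all these variables are independent. We regard it as a $G$-array by recording the indicator of each frame.

\begin{definition}
A $G$-array $X$ is \emph{representable} if it has the law of a family $(X'_e)$ of functions of the noise satisfying $gX'_e=X'_{ge}$ for all $g$ and $e$.
\end{definition}

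Such a representation is automatically local.

\begin{lemma}\label{lem:local}
A function of the noise that is fixed by $G_A$ depends only on $(\nu_C)_{C\subseteq A}$.
\end{lemma}
\begin{proof}
We may assume the function is bounded. Approximate it in $L^2$ by a function $h$ of $(\nu_C)_{C\subseteq B}$, where $B\supseteq A$. Choose $g\in G_A$ with $gB\cap B=A$. Then $gh$ is an equally good approximation, and $h,gh$ are conditionally independent given $(\nu_C)_{C\subseteq A}$.
\end{proof}

\subsection{Type Complexes}

\begin{definition}
Let $A$ be a blur and $\cB$ a nonempty $G_A$-invariant set of blurs properly containing $A$. A \emph{row} is a nonempty finite sequence from $\cB$ in which any two entries intersect in $A$. Its \emph{support} is the union of its entries. A \emph{marking} attaches to each row a finite nonempty set of \emph{marks}, $G_A$-equivariantly, so that each mark of a row with support $C$ has stabilizer $G_C$. For instance, the frames of the support form a marking.

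Let $E$ be the semi-simplicial set whose $n$-simplices are the rows of length $n+1$ together with a mark for each nonempty subsequence. Faces are obtained by deleting entries. We call $K=E/G_A$ a \emph{type complex over $A$}.
\end{definition}

We write $|\sigma|$ for the support of a simplex $\sigma$ of $E$, and give the empty simplex the support $A$. The stabilizer of $\sigma$ is $G_{|\sigma|}$.

An \emph{atom over $A$} is an $x\notin A$ such that $A\cup\{x\}$ is a blur. If $P$ is a $G_A$-orbit of atoms, we write $K(A,P)$ for a type complex with $\cB=\{A\cup\{x\}\mid x\in P\}$. When every $G_C$ is the pointwise stabilizer of $C$, we can give each row a single mark. The simplices of $K(A,P)$ are then just the types over $A$ of tuples of distinct elements of $P$. A complex is \emph{acyclic} if its reduced integral homology vanishes.

\subsection{Full Representation}

\begin{theorem}\label{thm:main}
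For an $\omega$-categorical structure $\M$ with a system of blurs, the following are equivalent.
\begin{itemize}
\item[(a)] Every $\M$-exchangeable structure in a finite signature is representable.
\item[(b)] Every $G$-array is representable.
\item[(c)] The intersection property holds, and for every blur $A$ and every orbit $P$ of atoms over $A$, the complex $K(A,P)$ is acyclic for some marking.
\item[(d)] The intersection property holds, and every type complex is contractible.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:fraisse}
Let $\M$ be ultrahomogeneous with $2$-DAP in a finite relational signature. Every $\M$-exchangeable structure has a representation \eqref{eq:rep} if and only if both of the following hold for pointwise stabilizers of finite sets:
\begin{itemize}
\item $\langle G_A,G_B\rangle=G_{A\cap B}$ for all $A$ and $B$;
\item for every $A$ and every $G_A$-orbit $P\subseteq M\sm A$, the complex of types over $A$ of tuples of distinct elements of $P$ is acyclic.
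\end{itemize}
\end{cor}
\begin{proof}
Use Example \ref{ex:basic}. The two kinds of noise are equivariant functions of each other. Indeed, $\prec_t$ selects the lexicographically least frame of $t$. Conversely, half the digits of $\xi_t$ give a uniform ordering of $t^\circ$, which $\varphi_t$ transports to $t$. By Lemma \ref{lem:local}, a representation of a relation on a tuple depends only on the noise within that tuple. By equivariance and ultrahomogeneity, the function involved can be chosen to depend only on the quantifier-free type of the tuple.
\end{proof}

The theorem concerns noise indexed by blurs, and we do not characterize representability by noise on arbitrary imaginaries. Such noise would be needed for an equivalence relation on pairs with infinitely many classes, a case also excluded in \cite{CT2}.

\subsection{Application to Amalgamation Classes}

Say that a system of blurs has \emph{$\odap$-DAP} if, in every type complex marked by frames and for all $n\geq2$, any $n+1$ simplices of dimension $n-1$ with matching faces form the boundary of an $n$-simplex. This says that amalgamation is possible once classes have been labeled coherently. It is our formulation of the hypothesis ``$\odap$-DAP up to $\sim_1,\dots,\sim_d$'' of \cite{CT2}, with no orderliness condition.

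\begin{cor}\label{cor:dap}
Over a system of blurs with $\odap$-DAP, every $G$-array is representable.
\end{cor}
\begin{proof}
Any two vertices of a type complex span an edge, by \eqref{eq:neumann}. So we can cone off all simplices from a fixed vertex by induction on dimension, and the complex is acyclic.

For the intersection property, let $A,B$ be incomparable blurs with frames $\alpha,\beta$. Put $C=A\cap B$ and $\Gamma=\langle G_A,G_B\rangle$. Suppose first that $g\in G_C$ and $gA\cap A=C$. Over $C$, fill a triangle having one edge with vertices $\alpha,g\alpha$ and two edges equal to a fixed edge with vertices $\alpha,\beta$. We obtain $h,h'\in G_C$ with $h\alpha=\alpha$, $h'\alpha=g\alpha$ and $h\beta=h'\beta$. Thus $g\in G_AG_BG_A\subseteq\Gamma$. For arbitrary $g\in G_C$, choose $\gamma\in G_C$ with $\gamma A\cap(A\cup gA)=C$. Then $\gamma$ and $g^{-1}\gamma$ lie in $\Gamma$, and so does $g$.
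\end{proof}

The corollary applies to the index structures of \cite{AP,JLSY}, where the type of a row is determined by the types of its entries. It also applies to the three examples that \cite[Section 3.2]{CT2} has to set aside. In the first, types of rows are again determined by their entries. In the other two, take $\Omega=M$ and let each $G_A$ also fix the three classes.

The next result needs no higher amalgamation at all.

\begin{cor}\label{cor:invariant}
Assume the intersection property, and that each $G_A$ is the pointwise stabilizer of $A$. Suppose that every orbit $P$ of atoms over a blur $A$ extends to an \emph{invariant type}: a choice of $G_D$-orbits $p_D\subseteq P\sm D$, for all blurs $D\supseteq A$, such that $p_{gD}=gp_D$ for $g\in G_A$ and $p_{D'}\subseteq p_D$ for $D\subseteq D'$. Then every $G$-array is representable.
\end{cor}
\begin{proof}
Put an element of $p_{|\sigma|}$ in front of each simplex $\sigma$. This is well defined on types and commutes with faces, so it contracts $K(A,P)$.
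\end{proof}

For example, $(\mathbb{Q},<)$ and the generic partial order have invariant types, and they weakly eliminate imaginaries \cite{JT}.

\begin{cor}\label{cor:free}
Let $\M$ be the limit of a free amalgamation class in a finite relational signature. Then every $\M$-exchangeable structure has a representation \eqref{eq:rep}. If $G$ is $k$-transitive, every $\M$-exchangeable structure of arity at most $k$ is exchangeable.
\end{cor}
\begin{proof}
Let $p_D$ consist of those $x\in P\sm D$ that occur in no relation of $\M|_{D\cup\{x\}}$ together with a point of $D\sm A$. This is an invariant type.

The intersection property is well known, and we include the argument. Let $C=A\cap B$. Call $\gamma\in G_C$ \emph{free} if $A\cup\gamma A$ is the free amalgam of $A$ and $\gamma A$ over $C$. The free elements form one double coset of $G_A$. Freely amalgamating two copies of $A\cup B$ over $B$ gives a free element of $G_B$, so all free elements lie in $\langle G_A,G_B\rangle$. Given $g\in G_C$, freely amalgamating $A\cup gA$ with a copy of $A$ over $C$ gives a $\gamma$ such that $\gamma$ and $g^{-1}\gamma$ are free. Hence $g\in\langle G_A,G_B\rangle$.

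For the last claim, $\M|_s$ carries no information in \eqref{eq:rep} when $|s|\leq k$.
\end{proof}

In particular, the hypothesis in \cite[Theorem A]{BJM} that only finitely many structures are forbidden can be dropped.

\begin{example}
Let $\M$ be the generic two-graph or the dense circular order. In either case the indicator of the ternary relation is a nonconstant $2$-cocycle modulo $2$ on $K(\emptyset,M)$. This complex has only one edge, so every $2$-coboundary is constant. Hence \eqref{eq:rep} fails for some $\M$-exchangeable structure. For the two-graph, such a structure appears in \cite{BJM}.
\end{example}

\section{Homology of Type Complexes}\label{sec:homology}

\subsection{From Atoms to All Type Complexes}

\begin{lemma}\label{lem:pi1}
For every type complex $K=E/G_A$, the complex $E$ is contractible. If the intersection property holds, $K$ is simply connected.
\end{lemma}
\begin{proof}
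Given a finite subcomplex of $E$, use \eqref{eq:neumann} to find $B\in\cB$ meeting each of its supports in $A$. Choosing marks for the rows that begin with $B$ extends the inclusion of the subcomplex to its cone. So $E$ is contractible and $K$ is connected.

A covering of $K$ pulls back to a trivial covering $E\times\Lambda$. The group $G_A$ acts on this diagonally, through some action on $\Lambda$, and the quotient is the original covering. The stabilizer $G_B$ of a vertex acts trivially on $\Lambda$. Two members of $\cB$ with intersection $A$ give stabilizers that generate $G_A$. So the covering is trivial.
\end{proof}

\begin{prop}\label{prop:atoms}
In Theorem \ref{thm:main}, \textup{(c)} implies \textup{(d)}.
\end{prop}
\begin{proof}
By Lemma \ref{lem:pi1} and the theorems of Hurewicz and Whitehead, it suffices to prove acyclicity. We show by induction on $n\geq0$ that $\tilde H_n(K)=0$ for all type complexes $K=E/G_A$.

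Let $x$ be an atom over $A$ with orbit $P$, and let $L/G_A$ be an acyclic complex $K(A,P)$. For $p,q\geq-1$ consider triples $(\sigma,\tau,\varphi)$ as follows: $\sigma$ is a $p$-simplex of $E$, $\tau$ is a $q$-simplex of $L$ with $|\sigma|\cap|\tau|=A$, and $\varphi$ assigns a frame of $|\sigma'|\cup|\tau'|$ to each pair of nonempty faces $\sigma',\tau'$ of $\sigma,\tau$. The free abelian groups $C_{p,q}$ on the $G_A$-orbits of these triples form a double complex.

Fixing the orbit of $\sigma$ gives the augmented chain complex of a type complex over $|\sigma|$. Its blurs are the sets $|\sigma|\cup\{y\}$ with $y\in P\sm|\sigma|$, and a mark of $\tau'$ consists of its mark in $L$ together with the frames of the pairs $(\sigma',\tau')$. In the same way, fixing $\tau$ gives a type complex $K_\tau$ over $|\tau|$, and $K_\emptyset=K$.

The complex $C_{-1,*}$ is exact by hypothesis, and by induction the other $C_{p,*}$ are exact in degrees $q<n$. So the total homology vanishes in degree $n-1$. By induction again, each $C_{*,q}$ is exact in degrees $p<n$. In the spectral sequence that begins with the homology of the $C_{*,q}$, the group $\tilde H_n(K)$ in position $(n,-1)$ must therefore be killed by the first differential. That is, $\tilde H_n(K)$ is generated by the images of the groups $\tilde H_n(K_\tau)$ for vertices $\tau$. Since $P$ is one orbit, all these $K_\tau$ are isomorphic over $K$. We have found a type complex over $A\cup\{x\}$ whose $n$-th homology maps onto that of $K$.

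Now fix $B\in\cB$ and apply this to the elements of $B\sm A$ in turn, predecessors first. We obtain a type complex $K'=E'/G_B$ with $\tilde H_n(K')\to\tilde H_n(K)$ onto. A simplex $\sigma'$ of $E'$ is a simplex $\sigma$ of $E$ with $|\sigma|\cap B=A$, together with extra frames, and its stabilizer is $G_{B\cup|\sigma|}$. We can therefore choose, $G_B$-equivariantly in $\sigma'$, a mark for the row consisting of $B$ followed by the row of $\sigma$. Together with a mark for $B$ itself, this extends $K'\to K$ to the cone on $K'$. So the map on homology is zero, and $\tilde H_n(K)=0$.
\end{proof}

\subsection{Homology as an Obstruction}

\begin{prop}\label{prop:necessary}
In Theorem \ref{thm:main}, \textup{(a)} implies \textup{(c)}.
\end{prop}
\begin{proof}
Every $G$-orbit with open stabilizers is an equivariant image of an orbit of tuples from $M$. So (a) implies that every $G$-array with finitely many values and finitely many orbits of indices is representable.

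Let $\Gamma=\langle G_A,G_B\rangle$, and represent the array of independent fair bits indexed by $G/\Gamma$. By Lemma \ref{lem:local}, the bit at the coset $\Gamma$ is a function of the noise within $A$, and also of the noise within $B$. So it is a function of the noise within $A\cap B$, and is fixed by $G_{A\cap B}$. As different cosets carry independent bits, $G_{A\cap B}\leq\Gamma$.

Suppose that $K=K(A,P)=E/G_A$ has $\tilde H_n(K)\neq0$. Then $n\geq1$. By $\omega$-categoricity, $K$ has finitely many simplices in each dimension. Hence for some $q$ there is a cocycle $\omega\in C^n(K;\Z/q)$ that is not a coboundary. Pull $\omega$ back to the contractible complex $E$. The cochains $c\in C^{n-1}(E;\Z/q)$ with $\delta c=\omega$ form a coset of a compact group, and a Haar-random element of this coset is a $G_A$-array. Independent copies of it, indexed by $G/G_A$, form a $G$-array on $G\times_{G_A}E_{n-1}$, which is representable. By Lemma \ref{lem:local}, we may thus assume that $c(\sigma)$ is a $G_A$-equivariant function of $(\nu_C)_{C\subseteq|\sigma|}$.

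Each blur $C\subseteq|\sigma|$ satisfies $C\sm A=|\rho|\sm A$ for exactly one face $\rho$ of $\sigma$, possibly empty. Encode all the $\nu_C$ belonging to $\rho$ by one uniform variable. This can be done equivariantly, since the stabilizer of $\rho$ fixes them. We obtain Borel functions $F_\sigma$, for $\sigma\in K_{n-1}$, with the following property. If $(\zeta_I)$ are independent uniform variables indexed by the finite sets $I\subseteq\N$, then almost surely
\[
\sum_{j=0}^n(-1)^jF_{d_j\tau}\big((\zeta_I)_{I\subseteq\{i_0,\dots,i_n\}\sm\{i_j\}}\big)=\omega(\tau)
\]
for all $\tau\in K_n$ and $i_0<\dots<i_n$. Fix such a realization, and color each $n$-element subset of $\N$ by the values that the functions $F_\sigma$ take on it. By Ramsey's theorem, some set of size $n+1$ has all its $n$-element subsets of the same color $(u(\sigma))_\sigma$. Then $\omega=\delta u$ on $K$, a contradiction.
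\end{proof}

\section{Isolating Hidden Dependence}\label{sec:hidden}

From now on we assume condition (d). All $\sigma$-algebras are taken modulo null sets. Given an array, $\cF_A$ denotes the $\sigma$-algebra of events fixed by $G_A$.

\subsection{Independent Systems}

An increasing family of $\sigma$-algebras $\cE_R$, indexed by blurs or by the finite subsets of a countable set, is an \emph{independent system} if for each $R$,
\[
\cE_R\perp\bigvee_{R'\not\supseteq R}\cE_{R'}\given\bigvee_{R'\subsetneq R}\cE_{R'}.
\]
Adding index sets one at a time, subsets first, gives two standard consequences.
\begin{itemize}
\item[(S1)] If $\Delta,\Delta'$ are downward closed families of index sets, the joins over $\Delta$ and over $\Delta'$ are conditionally independent given the join over $\Delta\cap\Delta'$.
\item[(S2)] Suppose $\cE_R$ is generated by variables $(U_{R'})_{R'\subseteq R}$. Their joint law is obtained by drawing each $U_R$ from its conditional law given $(U_{R'})_{R'\subsetneq R}$, in any order in which subsets come first. Each draw can be made by a Borel function of these variables and a fresh uniform variable.
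\end{itemize}

We will show that the $\cF_A$ form an independent system after a suitable extension. For a blur $D$, write $D_t=\{x\in D\mid x\not\geq t\}$. Consider the following statement.
\begin{itemize}
\item[$(\mathrm{I}_k)$] For every blur $A$, every set $T$ of $k$ atoms over $A$, and every blur $D\supseteq A\cup T$,
\[
\cF_{A\cup T}\perp\bigvee_{t\in T}\cF_{D_t}\given\bigvee_{t\in T}\cF_{A\cup(T\sm t)}.
\]
\end{itemize}

\begin{lemma}\label{lem:pairwise}
In every $G$-array, $\cF_A\perp\cF_B$ given $\cF_{A\cap B}$. In particular $(\mathrm{I}_1)$ holds.
\end{lemma}
\begin{proof}
For a set $\bar A$ of imaginaries, let $\cF_{\bar A}$ be generated by the events fixed by the pointwise stabilizer of some finite subset of $\bar A$. Jahel and Tsankov \cite[Theorem 3.4]{JT} prove that, for any measure-preserving action of $G$ and any algebraically closed $\bar A,\bar B\subseteq M^{\mathrm{eq}}$, we have $\cF_{\bar A}\perp\cF_{\bar B}$ given $\cF_{\bar A\cap\bar B}$.

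Take $\bar A$ to be the set of imaginaries fixed by $G_A$. The open subgroup $G_A$ is the stabilizer of one imaginary, so $\cF_{\bar A}=\cF_A$. The intersection property gives $\bar A\cap\bar B=\overline{A\cap B}$. It remains to see that $\bar A$ is algebraically closed. The pointwise stabilizer in $G_A$ of a finite $G_A$-orbit of imaginaries is open and normal. It contains $G_D$ for some $D\supseteq A$, and hence also $G_{gD}$ for some $g\in G_A$ with $gD\cap D=A$. So it equals $G_A$.
\end{proof}

\subsection{Sated Arrays}

Call a $G$-array $X$ \emph{sated} if the following holds for every blur $A$, every $G_A$-array $X'$ extending $X$, and all blurs $B_1,\dots,B_m\supseteq A$: a function of $X$ that is $\bigvee_i\cF'_{B_i}$-measurable is $\bigvee_i\cF_{B_i}$-measurable. Here $\cF'$ is computed in $X'$. The next lemma is Austin's argument \cite{Austin}.

\begin{lemma}\label{lem:sated}
Every $G$-array has a sated extension.
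\end{lemma}
\begin{proof}
For $h\in L^2$ and a finite list of blurs $B_i$, the quantity $\|\Ex[h\mid\bigvee_i\cF_{B_i}]\|_2$ is bounded and does not decrease under extension. Build a chain of $G$-arrays, treating one pair $(h,(B_i))$ at stage $n$ by bringing this quantity within $1/n$ of its supremum over all extensions. Arrange that every list is treated infinitely often with every member of a countable dense subset of the $L^2$ space of every stage. For the union $X$ of the chain, no extension by a $G$-array increases any of these quantities. This proves the required property when $X'$ is a $G$-array.

If $X'$ is only a $G_A$-array, take one translate of $X'$ for each coset in $G/G_A$, and make these translates conditionally independent given $X$. The result is a $G$-array which extends $X'$ as a $G_A$-array. So the previous case applies.
\end{proof}

\subsection{The Visible Factor}\label{sec:visible}

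Until Section \ref{sec:mainproof}, fix a sated array $X$ and $k\geq2$, and assume $(\mathrm{I}_j)$ for all $j<k$. Fix a blur $A$, put $H=G_A$, and let $V$ be the set of atoms over $A$. For finite $S\subseteq V$, abbreviate $G_{A\cup S}$ to $H_S$ and $\cF_{A\cup S}$ to $\cF_S$. We often write unions as juxtaposition. Applying $(\mathrm{I}_{|R|})$ over $A\cup(Q\sm R)$ gives, for $R\subseteq Q\subseteq S$ with $1\leq|R|<k$,
\begin{equation}\label{eq:lower}
\cF_Q\perp\bigvee_{r\in R}\cF_{S\sm r}\given\bigvee_{r\in R}\cF_{Q\sm r}.
\end{equation}
For a $k$-element set $T\subseteq V$ and $s\in V\sm T$, put
\[
\cF_{\partial T}=\bigvee_{t\in T}\cF_{T\sm t},\qquad
\cC_T^s=\bigvee_{t\in T}\cF_{(T\sm t)s},\qquad
\cZ_T^s=\cF_T\cap\cC_T^s.
\]
We think of $\cZ_T^s\supseteq\cF_{\partial T}$ as the part of $\cF_T$ that is visible from $s$.

\begin{lemma}\label{lem:project}
If $h\in L^2(\cC_T^s)$, then $\Ex[h\mid\cF_T]$ is $\cZ_T^s$-measurable.
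\end{lemma}
\begin{proof}
It suffices to treat $h=\prod_th_t$ with $h_t\in L^\infty(\cF_{(T\sm t)s})$. Let $\mathcal N$ be the join of the $\sigma$-algebras of all blurs that omit $s$. It is $H_s$-invariant, and $\Ex[h\mid\mathcal N]=\Ex[h\mid\cF_T]$ by Lemma \ref{lem:pairwise}. Let $X'$ consist of countably many copies of $X$, conditionally independent given $\mathcal N$, with the diagonal action of $H_s$. Each copy of $h$ is $\bigvee_t\cF'_{(T\sm t)s}$-measurable, and the averages of these copies converge to $\Ex[h\mid\mathcal N]$. Since $X$ is sated, this limit is $\cC_T^s$-measurable.
\end{proof}

\begin{lemma}\label{lem:mutual}
We have $\cZ_T^s\subseteq\bigvee_{t\in T}\cZ^t_{(T\sm t)s}$.
\end{lemma}
\begin{proof}
Put $S=Ts$ and $\cZ^v=\cZ^v_{S\sm v}$ for $v\in S$. Let $h_v\in L^\infty(\cF_{S\sm v})$. By Lemma \ref{lem:project}, the conditional expectation of $\prod_{v'\neq v}h_{v'}$ on $\cF_{S\sm v}$ is $\cZ^v$-measurable. Replacing one factor at a time, we get
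\[
\Ex\prod_{v\in S}h_v=\Ex\prod_{v\in S}\Ex[h_v\mid\cZ^v].
\]
Let $\mathcal Y=\bigvee_{t\in T}\cZ^t$ and $w=\prod_{t\in T}h_t$. Taking $h_s=1$, and multiplying each $h_t$ by an arbitrary element of $L^\infty(\cZ^t)$, shows that $\Ex[w\mid\mathcal Y]=\prod_t\Ex[h_t\mid\cZ^t]$. Taking $h_s=h\in L^\infty(\cZ^s)$ then gives $\Ex[hw]=\Ex\big[\Ex[h\mid\mathcal Y]\,w\big]$. The products $w$ span a dense subspace of $L^2(\cC_T^s)$, which contains both $h$ and $\Ex[h\mid\mathcal Y]$. So these two functions are equal.
\end{proof}

The next lemma shows that visibility does not depend on the position of the observer relative to $T$.

\begin{lemma}\label{lem:position}
If $b\in V\sm T$ lies in the $H$-orbit of an element of $Ts$, then $\cZ_T^s\subseteq\cZ_T^b$.
\end{lemma}
\begin{proof}
Let $S=Ts$ and $t\in T$, and put $U=T\sm t$. We first claim that for every $b\in V\sm S$,
\begin{equation}\label{eq:swap}
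\cZ^t_{Us}\subseteq\cZ^b_{Us}\quad\Longrightarrow\quad\cZ^s_{Ut}\subseteq\cZ^b_{Ut}.
\end{equation}
Indeed, Lemma \ref{lem:mutual} and the assumption give
\[
\cZ^s_{Ut}\subseteq\cZ^t_{Us}\vee\bigvee_{u\in U}\cF_{(U\sm u)ts}\subseteq\cF_{Ub}\vee\bigvee_{u\in U}\cF_{(U\sm u)tsb}.
\]
Take conditional expectations on $\cF_{Utb}$. This fixes functions measurable in $\cZ^s_{Ut}$ or in $\cF_{Ub}$. By \eqref{eq:lower} with $R=U$, it sends functions measurable in $\bigvee_u\cF_{(U\sm u)tsb}$ to functions measurable in $\bigvee_u\cF_{(U\sm u)tb}$. Hence $\cZ^s_{Ut}\subseteq\cF_{Ub}\vee\bigvee_u\cF_{(U\sm u)tb}=\cC^b_{Ut}$, proving \eqref{eq:swap}.

For $v\in S$, define
\[
W_v=(S\sm v)\cup\{b\in V\sm(S\sm v)\mid\cZ^v_{S\sm v}\subseteq\cZ^b_{S\sm v}\}.
\]
This set contains $S$. By \eqref{eq:swap}, applied to all pairs in $S$, it is a set $W$ that does not depend on $v$. An element $\gamma\in H_{S\sm v}$ acts trivially on $\cF_{S\sm v}$, so $\cZ^{\gamma b}_{S\sm v}=\gamma\cZ^b_{S\sm v}=\cZ^b_{S\sm v}$. Thus $W$ is invariant under every $H_{S\sm v}$. These groups generate $H$, by the intersection property. So $W$ contains the $H$-orbit of every element of $S$.
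\end{proof}

Fix an $H$-orbit $P\subseteq V$. For $|T|=k$, let $\cZ_T=\cZ_T^b$ for any $b\in P\sm T$. By Lemma \ref{lem:position} this does not depend on $b$. Put $\cZ_S=\cF_S$ if $|S|<k$, and let $\cZ_S$ be the join of the $\cZ_T$ over the $k$-element sets $T\subseteq S$ if $|S|>k$. This family is increasing and $H$-equivariant. Lemmas \ref{lem:mutual} and \ref{lem:position} give
\begin{equation}\label{eq:cone}
\cZ_T\subseteq\bigvee_{t\in T}\cZ_{(T\sm t)b}\qquad(|T|=k,\ b\in P\sm T).
\end{equation}

\begin{lemma}\label{lem:overb}
If $\emptyset\neq R\subseteq Q\subseteq S$ and $Q\sm R$ meets $P$, then
\[
\cZ_Q\perp\bigvee_{r\in R}\cZ_{S\sm r}\given\bigvee_{r\in R}\cZ_{Q\sm r}.
\]
\end{lemma}
\begin{proof}
By (S1), it suffices to show that $(\cZ_{Rb})_{R\subseteq V\sm b}$ is an independent system for each $b\in P$. If $|R|\geq k$, then $\cZ_{Rb}=\bigvee_r\cZ_{(R\sm r)b}$ by \eqref{eq:cone}, and there is nothing to prove. If $1\leq|R|<k$, then $\cZ_{(R\sm r)b}=\cF_{(R\sm r)b}$, and the claim follows from \eqref{eq:lower}.
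\end{proof}

Any failure of $(\mathrm{I}_k)$ is detected by this factor.

\begin{lemma}\label{lem:detect}
Suppose $|T|=k$, $T$ meets $P$, and $\cZ_T=\cF_{\partial T}$. Then $(\mathrm{I}_k)$ holds for $A$ and $T$.
\end{lemma}
\begin{proof}
Let $f\in L^\infty(\cF_T)$ satisfy $\Ex[f\mid\cF_{\partial T}]=0$, and let $h_v\in L^\infty(\cF_{D_v})$ for $v\in T$. We must show that $\Ex[f\prod_vh_v]=0$. Pick $t\in T\cap P$, and put $U=T\sm t$ and $w=f\prod_{u\in U}h_u$. It is enough to show that $\Ex[w\mid\cF_{D_t}]=0$.

Choose $\gamma\in G_{D_t}$ with $\gamma D\cap D=D_t$, and let $b=\gamma t\in P\sm T$. By Lemma \ref{lem:pairwise},
\[
\|\Ex[w\mid\cF_{D_t}]\|_2^2=\Ex[w\cdot\gamma w]=\Ex\Big[f\cdot\gamma f\cdot\prod_{u\in U}(h_u\cdot\gamma h_u)\Big].
\]
The function $h_u\cdot\gamma h_u$ is $\cF_{(D\cup\gamma D)_u}$-measurable, and $f\cdot\gamma f$ is $\cF_{Utb}$-measurable. By $(\mathrm{I}_{k-1})$ over $A\cup\{t,b\}$, we may replace the product over $U$ by a $\bigvee_u\cF_{(U\sm u)tb}$-measurable function. Since $\gamma f$ is $\cF_{Ub}$-measurable, the right side becomes $\Ex[fh]$ with $h\in L^\infty(\cC_T^b)$. By Lemma \ref{lem:project}, $\Ex[h\mid\cF_T]$ is measurable in $\cZ_T=\cF_{\partial T}$. So $\Ex[fh]=0$.
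\end{proof}

\section{Representations over Contractible Complexes}\label{sec:reps}

We keep the notation of Section \ref{sec:visible}. Our goal is to show that $\cZ_T=\cF_{\partial T}$, which we do by representing the factor $\cZ$.

\subsection{Configurations}

A \emph{framed set} is a finite $S\subseteq V$ together with a frame of each blur $C\subseteq A\cup S$ with $C\not\subseteq A$. Subsets inherit framings, and the stabilizer in $H$ of a framed set $S$ is $H_S$. So for the framed sets $R$ with $|R|\leq k$, we can choose $[0,1]$-valued variables $Y_R$ generating $\cZ_R$, with $Y_{\gamma R}=\gamma Y_R$ for $\gamma\in H$.

A \emph{configuration} is a countable set $J$ with a map $\pi$ to a framed set. A subset of $J$ is \emph{transversal} if $\pi$ is injective on it. An \emph{apex} is a transversal subset of size $k+1$ whose image lies in $P$.

Suppose $J$ is finite. A \emph{realization} of $J$ is a family of elements $\gamma_R\in H$, for transversal $R$, such that $\gamma_R\in\gamma_{R'}H_{\pi R'}$ whenever $R'\subseteq R$, and the points $\rho(j)=\gamma_{\{j\}}\pi(j)$ are distinct. A realization determines the array $Y_R=\gamma_RY_{\pi R}$, indexed by the transversal $R\subseteq J$ with $|R|\leq k$. Note that $Y_R$ generates $\cZ_{\rho R}$. For any such array and any $Q\subseteq J$, we write $Y(Q)$ for the subarray $(Y_R)_{R\subseteq Q}$ and for the $\sigma$-algebra it generates.

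Realizations exist. If $\pi$ is injective, take all $\gamma_R=1$. To add a new element $j'$ with $\pi(j')=\pi(j)$, let $S'=\{\rho(i)\mid\pi(i)\neq\pi(j)\}$. Use (B3) to choose $\gamma\in H_{S'}$ with $\gamma\rho(j)\notin\rho(J)$, and set $\gamma_{Rj'}=\gamma\gamma_{Rj}$.

\begin{lemma}\label{lem:canonical}
If $J$ has an apex $\bb$, the law of $Y(J)$ does not depend on the realization, and $(Y(R\bb))_{R\subseteq J\sm\bb}$ is an independent system.
\end{lemma}
\begin{proof}
The law of $Y(\bb)$ is that of $(Y_{\pi R})_{R\subseteq\bb}$. Let $R\subseteq J\sm\bb$ be nonempty. If $R$ is not transversal or $|R|>k$, no variable has an index containing $R$. Otherwise let
\[
Q=R\cup\{b\in\bb\mid\pi(b)\notin\pi(R)\}.
\]
This set is transversal, and it meets $\bb$ because $|\bb|>|R|$. Every transversal set between $R$ and $R\bb$ is contained in $Q$. Since $Y(Q)=\cZ_{\rho Q}$, Lemma \ref{lem:overb} gives
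\[
Y(Q)\perp\bigvee_{r\in R}Y(J\sm r)\given\bigvee_{r\in R}Y(Q\sm r).
\]
This proves independence. It also shows that the conditional law of the new variables at $R$ is determined by the law of $Y(Q)$, which is that of $(Y_{\pi R'})_{R'\subseteq Q}$. Now apply (S2).
\end{proof}

We call this the \emph{canonical law} on $J$. It is preserved by isomorphisms of configurations, by the action of $H$, and by restriction to subsets containing an apex. It therefore extends to infinite configurations with an apex. By (S1), if $Q$ contains an apex, then $(Y(RQ))_{R\subseteq J\sm Q}$ is an independent system, where $R$ ranges over finite sets.

\subsection{Lifting Over Horns}

Let $J$ be a finite configuration. A \emph{code} on $J$ is a family of Borel functions $f_R:[0,1]^{\mathcal P(R)}\to[0,1]$, for transversal $R\subseteq J$ with $|R|\leq k$. Let $\hat J=J\times\N$, where $\N=\{1,2,\dots\}$, with the induced map to the framed set. Write $\bar T$ for the projection to $J$ of $T\subseteq\hat J$. Given independent uniform variables $\xi_C$, a code generates the array
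\[
Y_T=f_{\bar T}\big((\xi_C)_{C\subseteq T}\big).
\]
Here $T$ and $C$ range over the transversal subsets of $\hat J$ of size at most $k$. The code is \emph{valid} if $J$ has an apex and this array has the canonical law on $\hat J$.

A code pulls back along any map of configurations $J'\to J$ commuting with $\pi$. If $J'$ has an apex, the pullback of a valid code is valid, because the map lifts to an injection $\hat J'\to\hat J$.

\begin{prop}\label{prop:horn}
Let $\bb$ be an apex of $J$, and let $\Delta$ be a downward closed family of subsets of $J\sm\bb$, possibly empty. Suppose we are given valid codes on the sets $R\bb$, for $R\in\Delta$, which agree on overlaps. Then they extend to a valid code on $J$.
\end{prop}
\begin{proof}
Adding sets to $\Delta$ one at a time, we may assume that $\Delta=\{R\mid R\subsetneq R_0\}$, where $R_0=J\sm\bb$. Identify $J$ with $J\times\{1\}$, and let $\hb=\bb\times\N$. Write $\xi(Q)$ for the $\sigma$-algebra generated by $(\xi_C)_{C\subseteq Q}$, and put
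\[
Y^-(R;Q)=\bigvee_{r\in R}Y((R\sm r)Q),\qquad\xi^-(R;Q)=\bigvee_{r\in R}\xi((R\sm r)Q).
\]
For $R\subseteq R_0$, consider the following condition on the generated array:
\begin{itemize}
\item[$(\mathrm{V}_R)$] $Y(R\hb)$ has the canonical law, and $Y(R\hb)\perp\xi^-(R;\hb)$ given $Y^-(R;\hb)$.
\end{itemize}

\emph{Step 1. If $(\mathrm{V}_R)$ holds for all $R$ in a downward closed family $\Delta'$, then the $Y_T$ with $\bar T\sm\bb\in\Delta'$ have the canonical joint law.}
Group these variables into blocks according to $\hat R=T\sm\hb$, and list the blocks with subsets first. The block $\hat R$ is $\xi(\hat R\hb)$-measurable, and the earlier blocks depend only on variables $\xi_C$ with $C\not\supseteq\hat R$. The conditional law of the block given all such $\xi_C$ is its conditional law given $\xi^-(\hat R;\hb)$. By hypothesis and symmetry, this is its canonical conditional law given $Y^-(\hat R;\hb)$. The canonical array has the same successive conditional laws, since $(Y(\hat R\hb))_{\hat R}$ is an independent system in it.

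\emph{Step 2. Condition $(\mathrm{V}_R)$ holds for $R\subsetneq R_0$.}
The law is canonical by validity. Let $R\neq\emptyset$, and let $h$ be bounded and $Y(R\hb)$-measurable with $\Ex[h\mid Y^-(R;\hb)]=0$. For $\epsilon\in\{1,2\}^R$, let $h_\epsilon$ be the copy of $h$ in which each $(r,1)$ is replaced by $(r,\epsilon_r)$. By validity and the independence of the canonical array over $\hb$, we have $\Ex\prod_\epsilon h_\epsilon=0$. Now let $g_r$ be $\xi((R\sm r)\hb)$-measurable with $|g_r|\leq1$. Apply Cauchy--Schwarz once for each $r\in R$, each time duplicating the variables whose index contains $r$. This gives
\[
\Big|\Ex\Big[h\prod_{r\in R}g_r\Big]\Big|^{2^{|R|}}\leq\Ex\prod_\epsilon h_\epsilon=0.
\]
Hence $\Ex[h\mid\xi^-(R;\hb)]=0$, as required.

\emph{Step 3. The missing functions can be chosen so that $(\mathrm{V}_{R_0})$ holds.}
If $R_0$ is not transversal or $|R_0|>k$, no functions are missing, and $(\mathrm{V}_{R_0})$ follows from Steps 1 and 2. Otherwise introduce one more copy $\bb^*=\bb\times\{0\}$ of the apex. For transversal $C\subseteq R_0\hb$ with $|C|\leq k$, let
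\[
U_C=(Y_T\mid T\sm\bb^*=C).
\]
Under the canonical law on $R_0\hb\bb^*$, these variables generate an independent system, by Lemma \ref{lem:canonical} with the apex $\bb^*$. The conditional law of $U_C$ given $(U_{C'})_{C'\subsetneq C}$ depends only on $\bar C$.

Generate the $U_C$ with $C\not\supseteq R_0$ from the given functions, using additional independent variables $\xi$ for the sets that meet $\bb^*$. By Steps 1 and 2 they have the canonical joint law. Then generate the $U_C$ with $C\supseteq R_0$ as in (S2), using fresh uniform variables $\eta_C$ and Borel rules that depend only on $\bar C$. The whole array on $R_0\hb\bb^*$ now has the canonical law.

For $C\supseteq R_0$, let $\xi_C$ be a uniform variable that encodes, by a rule depending only on $\bar C$, the variable $\eta_C$ and all the variables
\[
\xi_{R\cup(C\sm R_0)\cup\mathbf{c}}\qquad(R\subsetneq R_0,\ \emptyset\neq\mathbf{c}\subseteq\bb^*).
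\]
These lists are disjoint for different $C$. So the $\xi_C$ with $C\subseteq R_0\hb$ are independent and uniform. For $C\supseteq R_0$, the variable $Y_C$ is by construction a Borel function of $(\xi_{C'})_{C'\subseteq C}$, and this function depends only on $\bar C$. We take it as $f_{\bar C}$.

The array $Y(R_0\hb)$ has the canonical law, and it is a function of $Y^-(R_0;\hb\bb^*)$ and the fresh variables $\eta_C$. So for $(\mathrm{V}_{R_0})$ it suffices to show that
\[
Y^-(R_0;\hb\bb^*)\perp\xi^-(R_0;\hb)\given Y^-(R_0;\hb).
\]
Let $h$ be bounded and $Y^-(R_0;Q\bb^*)$-measurable, where $Q\subseteq\hb$ is finite. Let $h_n$ be its copy with $\bb^*$ replaced by $\bb\times\{n\}$. The function $h$ and the $h_n$ for large $n$ are conditionally i.i.d.\ given $\xi^-(R_0;Q)$. The averages of the $h_n$ therefore converge to
\[
\Ex[h\mid\xi^-(R_0;Q)]=\Ex[h\mid\xi^-(R_0;\hb)].
\]
Each $h_n$ is $Y^-(R_0;\hb)$-measurable, and so is the limit. This proves $(\mathrm{V}_{R_0})$.

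By Step 1, the completed code is valid.
\end{proof}

\subsection{Lifting Over Type Complexes}

Contractibility is used in the next proof, and nowhere else in Sections \ref{sec:hidden} and \ref{sec:reps}.

\begin{prop}\label{prop:global}
There is an $H$-equivariant choice of Borel functions $f_R$, for framed sets $R$ with $|R|\leq k$, such that for every framed set $S$ the arrays
\[
\big(f_R((\xi_{R'})_{R'\subseteq R})\big)_{R\subseteq S}\qquad\text{and}\qquad(Y_R)_{R\subseteq S}
\]
have the same law. Here the $\xi_{R'}$ are independent and uniform.
\end{prop}
\begin{proof}
For a framed set $S$, consider sequences $(\bb_0,\dots,\bb_n)$ of pairwise disjoint $(k+1)$-element subsets of $P\sm S$, together with a framing of $S\bb_0\cdots\bb_n$ that extends the framing of $S$. Their $H_S$-orbits form a type complex over $A\cup S$. A mark of a row is a choice of frames for those blurs within its support that meet every $\bb_i$ in the row. This complex is contractible by (d).

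Let $K_S$ be the simplicial set obtained by freely adjoining degeneracies, so that entries may now be repeated consecutively. It has the same geometric realization. To a simplex $\sigma$ of $K_S$ attach the configuration
\[
J_\sigma=S\sqcup\bb_0\sqcup\dots\sqcup\bb_n
\]
with its natural map to the framed union. This is well defined up to a canonical isomorphism, because the stabilizer of a simplex fixes the union pointwise. Each $\bb_i$ is an apex, and the face and degeneracy operators induce maps of configurations. For $s\in S$, restricting the framing gives a simplex of $K_{S\sm s}$ with configuration $J_\sigma\sm s$.

By induction on $|S|$, we assign a valid code on $J_\sigma$ to every simplex $\sigma$ of $K_S$. The assignment will be $H$-equivariant in $S$, compatible with the simplicial operators, and such that
\begin{itemize}
\item[$(*)$] for each $s\in S$, the restriction of the code to $J_\sigma\sm s$ is the code assigned over $S\sm s$.
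\end{itemize}
It suffices to treat one $S$ from each $H$-orbit. Let $\mathcal K_S$ be the simplicial set of pairs consisting of a simplex $\sigma$ of $K_S$ and a valid code on $J_\sigma$ satisfying $(*)$. We need a section of the projection $\mathcal K_S\to K_S$.

The projection is a Kan fibration. Indeed, a lift of the $i$-th horn of $\sigma$ prescribes valid codes on $J_\sigma\sm\bb_j$ for $j\neq i$, while $(*)$ prescribes valid codes on $J_\sigma\sm s$ for $s\in S$. These codes agree on overlaps, and all their domains contain the apex $\bb_i$. By Proposition \ref{prop:horn} they extend to a valid code on $J_\sigma$, which fills the horn. The same proposition shows that $\mathcal K_S$ has a vertex.

Since $K_S$ is contractible, the inclusion of a vertex into $K_S$ is a trivial cofibration. Kan fibrations have the lifting property for such maps \cite[Chapter I, Section 11]{GJ}. So a section exists, and the induction is complete.

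Since $K_S$ is connected, all the codes assigned over $S$ restrict to the same functions $f_R$, $R\subseteq S$. By $(*)$, each $f_R$ depends only on the framed set $R$. The claim about laws follows by restricting a valid code on a vertex of $K_S$ to the transversal set $S$.
\end{proof}

\begin{cor}\label{cor:trivial}
We have $\cZ_T=\cF_{\partial T}$ for every $k$-element set $T\subseteq V$.
\end{cor}
\begin{proof}
Choose independent uniform frames $\varphi_C$ for the blurs $C$ with $\emptyset\neq C\sm A\subseteq V$. They turn each finite $R\subseteq V$ into a random framed set $R^\varphi$. Form the $H$-arrays $(X,\varphi)$ and $(\xi,\varphi)$, where in each case $\varphi$ is independent of the other component, and $\xi$ consists of independent uniform variables $\xi_R$ for finite $R\subseteq V$. By Proposition \ref{prop:global}, their factors
\[
\big(\varphi,(Y_{R^\varphi})_R\big)\qquad\text{and}\qquad\big(\varphi,(f_{R^\varphi}((\xi_{R'})_{R'\subseteq R}))_R\big)
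\]
have the same law. Identify these factors and make the two arrays conditionally independent over them. The result is an $H$-array $X'$ extending $X$.

In $X'$, the variables $\mu_R=(\xi_R,(\varphi_C)_{C\sm A=R})$ are independent, and $\mu_R$ is fixed by $H_R$. For $|R|\leq k$, the $\sigma$-algebra $\cZ_R$ is contained in the one generated by $R^\varphi$ and $Y_{R^\varphi}$, hence in $\sigma(\mu_{R'}\mid R'\subseteq R)$. Apply this to $T$ and, using \eqref{eq:cone}, to the sets $(T\sm t)b$ for some $b\in P\sm T$. We get
\[
\cZ_T\subseteq\sigma(\mu_R\mid R\subseteq T)\cap\sigma(\mu_R\mid R\not\supseteq T)=\sigma(\mu_R\mid R\subsetneq T)\subseteq\bigvee_{t\in T}\cF'_{T\sm t}.
\]
Since $X$ is sated, $\cZ_T\subseteq\cF_{\partial T}$.
\end{proof}

\subsection{Main Theorem}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (b) implies (a). Propositions \ref{prop:necessary} and \ref{prop:atoms} show that (a) implies (c) and (c) implies (d).

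Assume (d), and let $X$ be a $G$-array. By Lemma \ref{lem:sated} we may assume that $X$ is sated. Lemma \ref{lem:pairwise} gives $(\mathrm{I}_1)$. Suppose $(\mathrm{I}_j)$ holds for $j<k$. Given $A$ and $T$, take $P$ to be the orbit of an element of $T$. Corollary \ref{cor:trivial} and Lemma \ref{lem:detect} then give $(\mathrm{I}_k)$. So $(\mathrm{I}_k)$ holds for all $k$.

Let $B$ be a nonempty blur, $T$ its set of maximal elements, and $A=B\sm T$. Every blur that does not contain $B$ omits an element of $T$. So $(\mathrm{I}_{|T|})$ shows that the $\cF_B$ form an independent system.

For each frame $\varphi$ of a blur $B$, choose a variable $W_\varphi$ generating $\cF_B$, equivariantly in $\varphi$. Let $W_B$ be the family of the $W_\varphi$ over the frames of $B$. For each representative $B^\circ$, choose a Borel rule that draws $W_{B^\circ}$ from its conditional law given $(W_C)_{C\subsetneq B^\circ}$, using one uniform variable. Now define $W'_B$ from the noise by recursion on $B$: transport this rule to $B$ by an element of the coset $\varphi_B$, and apply it to $(W'_C)_{C\subsetneq B}$ and $\xi_B$. The choice of element does not matter, since $G_{B^\circ}$ fixes all frames of blurs contained in $B^\circ$.

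The family $W'$ is an equivariant function of the noise. By (S2), conditionally on the frames, it has the law of $W$. By (B2), each $X_e$ is a function of $W$, and these functions are almost surely equivariant. Applying them to $W'$ represents $X$.
\end{proof}

\end{document}
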